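\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem*{corBone}{Corollary B1}
\newtheorem*{corBtwo}{Corollary B2}
\newtheorem*{MPT}{The Maurey--Pisier--Talagrand theorem}
\newtheorem*{Kwap}{Kwapie\'n's theorem}
\newtheorem*{JPfact}{The Junge--Parcet factorization theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ten}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

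\begin{document}

\title{Cotype implies type for operator spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

Type and cotype connect three aspects of a Banach space: the size of its Rademacher sums, the summing properties of linear maps, and the distance from its finite dimensional subspaces to Hilbert space. Two classical results account for much of this connection.

\begin{MPT}[\cite{MP,T}]
Let $2\le q<\infty$. A Banach space whose identity is $(q,1)$-summing has cotype $r$ for every $r>q$. If $q>2$, it has cotype $q$.
\end{MPT}

\begin{Kwap}[\cite{Kw}]
A Banach space of type $2$ and cotype $2$ is isomorphic to a Hilbert space.
\end{Kwap}

Cotype alone says nothing about type. The space $\ell_1$ has cotype $2$, yet it has no nontrivial type, its dual has no finite cotype, and its subspaces $\ell_1^n$ are as far from Hilbert space as possible.

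We study these matters for an operator space $X\ne0$, using Pisier's vector-valued $L_p$ spaces \cite{P2}. Let $\eps_1,\dots,\eps_n$ be the coordinates on $\Omega_n=\{-1,1\}^n$ and let $\Rad_p^n(X)\subset L_p(\Omega_n;X)$ be the space of sums $\sum_k\eps_kx_k$. We match $\eps_k$ with the $k$-th unit vector $\delta_k$ of $\ell_p$, and write $p'$ for the conjugate exponent of $p$. For $1<p\le2\le q<\infty$:
\begin{itemize}
\item $X$ has \emph{cb-cotype $q$} if
$$c_q^{cb}(X)=\sup_n\big\|\Rad_q^n(X)\to\ell_q^n(X)\big\|_{cb}<\infty,$$
\item $X$ has \emph{cb-type $p$} if
$$t_p^{cb}(X)=\sup_n\big\|\ell_p^n(X)\to\Rad_p^n(X)\big\|_{cb}<\infty,$$
\item $id_X$ is \emph{completely $(q,1)$-summing} if
$$\pi_{q,1}^{cb}(X)=\big\|id:\ell_1\ten_{\min}X\to\ell_q(X)\big\|_{cb}<\infty.$$
\end{itemize}
The first two conditions mean that the Banach space $S_q(X)$ has cotype $q$, respectively that $S_p(X)$ has type $p$.

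Close variants of these two notions were introduced by Garc\'ia-Cuerva and Parcet \cite{GP}, who proved that type $2$ and cotype $2$ together characterize the operator Hilbert space $OH$. Parcet \cite{Pa} showed that the row and column spaces are B-convex but have no nontrivial type, so the classical route to the Maurey--Pisier theorem is closed. Junge and Parcet \cite{JP1} found that the best type and cotype exponents of $L_p$ are $\min(p,p')$ and $\max(p,p')$. A different family of notions is due to Lee \cite{L1}. The definitions of cb-cotype and of completely $(q,1)$-summing maps come from \cite{JP2}, where it is shown that $\pi_{q,1}^{cb}(X)\le c_q^{cb}(X)$. For matrix algebras, the main theorem of that paper gives the following.

\begin{JPfact}[\cite{JP2}]
Let $id_X$ be completely $(q,1)$-summing and let $q<r<\infty$. Every map $u:M_n\to X$ can be written as $u(x)=w(axb)$ with
$$\|a\|_{2r}\,\|w:S_r^n\to X\|_{cb}\,\|b\|_{2r}\le c(q,r)\,\pi_{q,1}^{cb}(X)\,\|u\|_{cb}.$$
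\end{JPfact}

This leaves the basic structural questions of the theory. Does the summing property imply cotype? How is cotype related to type and to duality? What does the best cotype exponent measure? We answer these questions for arbitrary operator spaces. Our first result is that Talagrand's theorem holds, and that either half of the hypothesis in Kwapie\'n's theorem is enough.

\begin{theoA}
Let $X$ be an operator space.
\begin{itemize}
\item[i)] If $2<q<\infty$, then $id_X$ is completely $(q,1)$-summing if and only if $X$ has cb-cotype $q$, if and only if $X^*$ has cb-type $q'$. More precisely,
$$\pi_{q,1}^{cb}(X)\le c_q^{cb}(X)\le t_{q'}^{cb}(X^*)\le c(q)\,\pi_{q,1}^{cb}(X)^2.$$
\item[ii)] $X$ has cb-cotype $2$ if and only if it has cb-type $2$, if and only if it is completely isomorphic to $OH(I)$ for some set $I$. In that case
$$d_{cb}(X,OH(I))\le\min\big\{c_2^{cb}(X),t_2^{cb}(X)\big\}^2.$$
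\end{itemize}
\end{theoA}

The second part reflects a general phenomenon. Let $R^n$ and $C^n$ be the $n$-dimensional row and column spaces, let $\widehat\ten$ be the operator space projective tensor product, and put
$$\rho_n(X)=\max_{H\in\{R^n,C^n\}}\big\|id:H\ten_{\min}X\to H\,\widehat\ten\,X\big\|_{cb}.$$
One always has $\rho_n(X)\le n$. The following is our main result.

\begin{theoB}
Let $X$ be an operator space and $2\le q<\infty$. If one of the following conditions holds, then all of them hold with $q$ replaced by any $r\in(q,\infty)$.
\begin{itemize}
\item[i)] $id_X$ is completely $(q,1)$-summing.
\item[ii)] $X$ has cb-cotype $q$.
\item[iii)] $X^*$ has cb-cotype $q$.
\item[iv)] $X$ has cb-type $q'$.
\item[v)] Every cb-map from the compact operators $S_\infty$ into $S_2(X)$ is completely $q$-summing.
\item[vi)] For every cb-map $T:S_{q'}\to S_q$, the map $T\ten id_X$ is completely bounded from $S_{q'}(X)$ to $S_q(X)$.
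\item[vii)] $\rho_n(X)=O(n^{1/q'})$.
\end{itemize}
\end{theoB}

An operator space therefore has a single critical exponent
$$q(X)=\inf\big\{q\ge2 \,\big|\, X\text{ has cb-cotype }q\big\}\in[2,\infty],$$
and its critical type exponent is $q(X)'$. The symmetry found for $L_p$ in \cite{JP1} is thus shared by all operator spaces. The implication from v) to ii) is a converse to the Junge--Parcet theorem.

The exponent $q(X)$ has a geometric meaning. Let
$$\Delta_n(X)=\sup\big\{d_{cb}(E,OH_n)\,\big|\,E\subset S_2(X),\ \dim E=n\big\}.$$

\begin{theoC}
Every operator space $X$ satisfies
$$n^{\frac12-\frac1{q(X)}}\le\Delta_n(X)\le n^{\frac12-\frac1{q(X)}+o(1)}.$$
Moreover, if $r>q(X)$, every $n$-dimensional subspace of $S_2(X)$ is the range of a projection of cb-norm at most $c(X,r)\,n^{1/2-1/r}$.
\end{theoC}

In particular, $X$ has no finite cb-cotype exactly when Pisier's universal bound $\Delta_n(X)\le\sqrt n$ from \cite{P1} is an equality for all $n$. If it is strict for one $n$, there is a power saving for all large $n$. Upper bounds of this kind were known for spaces obtained by complex interpolation with $OH$, see \cite{L2} and \cite[Section 12]{P4}. Here they follow from the summing property alone.

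Theorem B gives cotype some permanence properties which it lacks for Banach spaces.

\begin{corBone}
For nonzero operator spaces $X,Y$ and a proper closed subspace $X_0\subset X$,
$$q(X^*)=q(X),\qquad q(X/X_0)\le q(X),\qquad q(X\ten_hY)=\max\{q(X),q(Y)\}.$$
If $q(X)<\infty$, then $S_2(X)$ is K-convex.
\end{corBone}

It also turns the operator space Rosenthal theorem of \cite{JP2}, whose hypothesis concerns $X^*$, into a formula in terms of $X$ and a test involving a single integer $n$.

\begin{corBtwo}
Let $1\le p<2$ and $X\subset L_p(\mathcal M)$. The supremum of those $r\in[p,2]$ for which $X$ embeds completely isomorphically into a noncommutative $L_r$ space is $q(X)'$. It exceeds $p$ if and only if $\rho_n(X)<n^{1/p}$ for some $n$.
\end{corBtwo}

As a further application, we show that every $n$-dimensional subspace of a space of cb-cotype $q$ has exactness constant at least of order $n^{1/2q}$, and that this order is optimal.

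The proofs translate every condition into an estimate for the flip which moves a Hilbertian factor from one side of $X$ to the other in a Haagerup tensor product. Flips are self-dual, which is the reason behind Theorem B. The translation uses teleportation and superdense coding \cite{BB,BW}, in the coherent form due to Harrow \cite{Ha}. Junge and Palazuelos \cite{JPa} have already used these two protocols to construct embeddings between vector-valued Schatten classes. The main step is then to pass from a flip estimate which depends on the dimension to one which does not. For this we combine the Gaussian matrix inequality of Haagerup and Thorbj\o rnsen \cite{HT} with the change of density from the operator space Grothendieck theorem \cite{HM,PS}, in the finite dimensional form of Regev and Vidick \cite{RV}.

\section{Flips of Haagerup tensors}\label{S1}

We write $A\lesssim B$ when $A\le cB$ for an absolute constant $c$. An exponent such as $1/2q$ means $1/(2q)$.

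\subsection{Row and column spaces}

Let $C_p=[C,R]_{1/p}$ and $R_p=[R,C]_{1/p}$, with canonical bases $(e_k)$. Thus $C_\infty=C$, $C_1=R$, $C_2=OH$ and $R_p=C_{p'}$. We shall freely use the following facts from \cite{ER,P1,P2,P3,X}.

\begin{itemize}
\item[a)] The Haagerup tensor product is associative and injective, and it commutes with complex interpolation. We have $(E\ten_hF)^{\op}=F^{\op}\ten_hE^{\op}$, and $(E\ten_hF)^*=E^*\ten_hF^*$ if one factor is finite dimensional. Moreover,
\begin{align*}
C\ten_hE&=C\ten_{\min}E,& E\ten_hR&=E\ten_{\min}R,\\
E\ten_hC&=E\,\widehat\ten\,C,& R\ten_hE&=R\,\widehat\ten\,E.
\end{align*}

\item[b)] The space $C_p$ is Hilbertian and homogeneous, which means that contractions on it are complete contractions. We have $C_p^*=C_p^{\op}=R_p$ and $C_p^m\ten_hC_p^n=C_p^{mn}$, and
\begin{equation}\label{ident}
\big\|id:C_s^n\to C_t^n\big\|_{cb}=n^{\frac12|\frac1s-\frac1t|}.
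\end{equation}

\item[c)] We have $S_p^m(E)=C_p^m\ten_hE\ten_hR_p^m$, with diagonal $\ell_p^m(E)$. The norm of a block diagonal matrix in $S_p(E)$ is the $\ell_p$-sum of the norms of its blocks. Fubini's identity $S_p^m(L_p(\Omega;E))=L_p(\Omega;S_p^m(E))$ holds completely isometrically. For every $p$ and every $u:E\to F$,
\begin{equation}\label{cbSp}
\|u\|_{cb}=\sup_m\big\|id\ten u:S_p^m(E)\to S_p^m(F)\big\|.
\end{equation}
\end{itemize}

Let $\Lambda_n^X:L_q(\Omega_n;X)\to\ell_q^n(X)$ be the coefficient map $f\mapsto(\mathbb E\,\eps_kf)_{k\le n}$. It extends the map in the definition of cb-cotype, and it is in duality with the map in the definition of cb-type. Hence
\begin{equation}\label{dual}
\begin{aligned}
c_q^{cb}(X)&\le\sup_n\|\Lambda_n^X\|_{cb}=t_{q'}^{cb}(X^*),\\
c_q^{cb}(X^*)&\le\sup_n\|\Lambda_n^{X^*}\|_{cb}=t_{q'}^{cb}(X).
\end{aligned}
\end{equation}

\subsection{The flip constants}

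For $1\le s,t\le\infty$, let $\sigma_n(X;s,t)$ be the larger of the cb-norms of the two flips
$$X\ten_hC_s^n\to C_t^n\ten_hX\qquad\text{and}\qquad R_s^n\ten_hX\to X\ten_hR_t^n.$$
The second flip for $X$ is the opposite of the first flip for $X^{\op}$. The constants $c_q^{cb}$, $\pi_{q,1}^{cb}$ and $\sigma_n$ are the same for $X$ and $X^{\op}$. When we bound $\sigma_n$ in terms of them, it is therefore enough to treat the first flip. By a) we have $\rho_n(X)=\sigma_n(X;1,1)$. We also set
$$\gamma_q(X)=\sup_n\sigma_n(X;q,q).$$

\begin{lemma}\label{basic}
Let $2\le q\le\infty$.
\begin{itemize}
\item[i)] The following inequalities hold:
\begin{align*}
\rho_n(X)&\le n^{1/2q'}\sigma_n(X;1,q),\\
\rho_n(X)&\le n^{1/q'}\sigma_n(X;q,q),\\
\sigma_n(X;q',q)&\le n^{\frac12-\frac1q}\gamma_q(X).
\end{align*}
\item[ii)] $\rho_n(X^*)=\rho_n(X)$ and $\gamma_q(X^*)=\gamma_q(X)$.
\item[iii)] If $\rho_n(X)\le n^{1/q'}$ for one $n\ge2$, then $\rho_m(X)=O(m^{1/q'})$.
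\item[iv)] $\gamma_\infty(X)\le1$, $\gamma_q(X\ten_hY)\le\gamma_q(X)\gamma_q(Y)$ and $\gamma_q(S_2(X))\le\gamma_q(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part i) follows from \eqref{ident}. Taking adjoints exchanges the two flips and gives $\sigma_n(X^*;s,t)=\sigma_n(X;t,s)$, which proves ii). Since $R^{nm}=R^n\ten_hR^m$, flipping one factor at a time gives $\rho_{nm}\le\rho_n\rho_m$. As $\rho_m$ is nondecreasing, iii) follows.

For $q=\infty$ the flips are the canonical complete contractions from the projective to the minimal tensor product. The estimate for $X\ten_hY$ is obtained by moving the Hilbertian factor past $Y$ and $X$ in turn. Finally, $\gamma_2(OH)=1$ by b), so that $\gamma_q(OH)\le1$ by interpolation, and $S_2(X)=OH\ten_hX\ten_hOH$.
\end{proof}

\subsection{Teleportation and superdense coding}

Fix $2\le q<\infty$ and consider
\begin{align*}
f_n(s)&=\big\|X\ten_hR_s^n\to C_q^n\ten_hX\big\|_{cb},& x\ten e_k&\mapsto e_k\ten x,\\
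d_n(s)&=\big\|X\ten_hR_s^n\to\ell_q^n(X)\big\|_{cb},& x\ten e_k&\mapsto\delta_k\ten x.
\end{align*}
The first map moves the index $k$ from right to left. The second only copies it, because $\delta_k\ten x$ is the diagonal matrix $e_k\ten x\ten e_k$. Each of these operations can simulate the other.

\begin{lemma}\label{tele}
We have
$$f_n(s)\le n^{\frac12+\frac1{2s}-\frac3{2q}}\,d_{n^2}(s)\qquad\text{and}\qquad d_{n^2}(q)\le n^{\frac1q-\frac12}f_n(q).$$
\end{lemma}

\begin{proof}
Choose unitaries $W_1,\dots,W_{n^2}\in M_n$ which are orthogonal for the trace, for instance the Weyl matrices. For any operator space $Y$, the map $J(y)=\sum_{j\le n}e_j\ten y\ten e_j$ is a complete isometry from $Y$ into $M_n(Y)=C^n\ten_hY\ten_hR^n$. By \eqref{ident},
$$\big\|J:Y\to C_q^n\ten_hY\ten_hR_s^n\big\|_{cb}\le n^{\frac1{2q}+\frac1{2s}}.$$

For the first inequality take $Y=X\ten_hR_s^n$. After $J$, apply on $R_s^{n^2}$ the unitary $e_i\ten e_j\mapsto n^{-1/2}\sum_g(W_g)_{ji}\,e_g$. This sends $x\ten e_i$ to
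$$n^{-1/2}\sum_gW_ge_i\ten x\ten e_g\in C_q^n\ten_hX\ten_hR_s^{n^2}.$$
At the cost of $d_{n^2}(s)$ we pass to $C_q^n\ten_h\ell_q^{n^2}(X)=\ell_q^{n^2}(C_q^n\ten_hX)$. Now apply $W_g^*$ in the $g$-th summand and average over $g$. This last map takes values in $C_q^n\ten_hX$ and has cb-norm at most $n^{-2/q}$. The whole composition sends $x\ten e_i$ to $n^{-1/2}e_i\ten x$, and the first inequality follows.

For the second take $s=q$ and $Y=X\ten_hR_q^{n^2}$. After $J$, apply on $R_q^{n^3}$ the unitary $e_g\ten e_j\mapsto W_ge_j\ten e_g$. Then flip the factor $R_q^n$ next to $X$, at the cost of $f_n(q)$. This sends $x\ten e_g$ to
$$\Big(\sum_je_j\ten W_ge_j\Big)\ten x\ten e_g\in C_q^{n^2}\ten_hX\ten_hR_q^{n^2}.$$
The vectors in parentheses are orthogonal and have length $\sqrt n$. A unitary on $C_q^{n^2}$ therefore turns the result into $\sqrt n\,e_g\ten x\ten e_g$, so that $\sqrt n\,d_{n^2}(q)\le n^{1/q}f_n(q)$.
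\end{proof}

\begin{proposition}\label{toflip}
For $2\le q<\infty$,
$$\sigma_n(X;1,q)\le\pi_{q,1}^{cb}(X)\,n^{1/2q'}\qquad\text{and}\qquad\sigma_n(X;q',q)\le c_q^{cb}(X)\,n^{\frac12-\frac1q}.$$
\end{proposition}

\begin{proof}
Applying the $k$-th coordinate functional of $R_q^N$ in the $k$-th summand defines a complete contraction
$$\Theta:\ell_q^N(X)\ten_hR_q^N=\ell_q^N(X\ten_hR_q^N)\to\ell_q^N(X).$$

The map $e_k\mapsto\delta_k\ten e_k$ is a complete contraction from $R^N$ to $\ell_1^N\ten_{\min}R^N$, since $\sum_ka_ka_k^*\ten U_kU_k^*\le\sum_ka_ka_k^*\ten1$ for contractions $U_k$. Tensoring it with $id_X$ gives the first arrow in
$$X\ten_hR^N\to(\ell_1^N\ten_{\min}X)\ten_hR^N\to\ell_q^N(X)\ten_hR_q^N\xrightarrow{\ \Theta\ }\ell_q^N(X).$$
Hence $d_N(\infty)\le\pi_{q,1}^{cb}(X)N^{1/2q}$.

Similarly, $x\ten e_k\mapsto\eps_kx\ten e_k$ is a complete contraction from $X\ten_hR_q^N$ into $L_q(\Omega_N;X\ten_hR_q^N)$, by homogeneity and c). By Fubini's identity and injectivity, it gives the first arrow in
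$$X\ten_hR_q^N\to\Rad_q^N(X)\ten_hR_q^N\to\ell_q^N(X)\ten_hR_q^N\xrightarrow{\ \Theta\ }\ell_q^N(X).$$
Hence $d_N(q)\le c_q^{cb}(X)$. We conclude by Lemma \ref{tele} with $N=n^2$, for $s=\infty$ and for $s=q$.
\end{proof}

\begin{proposition}\label{fromflip}
Let $2\le q<\infty$. If $\sigma_n(X;q',q)\le Kn^{1/2-1/q}$ for all $n$, then
$$\sup_n\big\|\Lambda_n^X:L_q(\Omega_n;X)\to\ell_q^n(X)\big\|_{cb}\le K^2.$$
\end{proposition}

\begin{proof}
Lemma \ref{tele} gives $d_n(q)\le d_{n^2}(q)\le K$. Let $N=2^n$ and define a contraction $V:\C^N\ten\C^N\to\C^n$ by
$$V(e_\omega\ten e_\omega)=N^{-1/2}\sum_k\eps_k(\omega)e_k,\qquad V(e_\omega\ten e_{\omega'})=0\quad(\omega\ne\omega').$$
Consider the composition
$$L_q(\Omega_n;X)\to C_q^N\ten_hX\ten_hR_q^N\to X\ten_hR_q^{N^2}\xrightarrow{id\ten V}X\ten_hR_q^n\to\ell_q^n(X).$$
The first arrow is the diagonal embedding, of cb-norm $N^{1/q}$. The second is the flip of $C_q^N=R_{q'}^N$, of cb-norm at most $KN^{1/2-1/q}$. The last has cb-norm $d_n(q)$. The composition equals $\sqrt N\Lambda_n^X$, and its cb-norm is at most $K^2\sqrt N$.
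\end{proof}

\section{Probabilistic estimates for flips}\label{S2}

In this section we show that flip estimates improve themselves. For a family $a=(a_i)$ of possibly rectangular matrices, write
$$\|a\|_R=\Big\|\sum_ia_ia_i^*\Big\|^{1/2},\qquad\|a\|_C=\Big\|\sum_ia_i^*a_i\Big\|^{1/2},$$
and let $\|a\|_{C_p}$ be the norm of $\sum_ia_i\ten e_i$ as a matrix over $C_p$. By the definition of the Haagerup norm, a matrix over $X\ten_hC_p^n$ of norm less than $1$ has the form
\begin{equation}\label{haag}
\sum_{i\le n}ya_i\ten e_i,\qquad\|y\|<1,\quad\|a\|_{C_p}<1,
\end{equation}
where $y$ is a matrix over $X$ and the $a_i$ are scalar matrices.

\subsection{A decomposition in $C_p$}

We need the description of $C_p$ as a quotient of a subspace of $R\oplus C$, see \cite{X} and \cite[Lemma 2.2]{JP2}. We include a short proof by Cwikel's periodization \cite{Cw}, which gives an absolute constant.

\begin{lemma}\label{Jdec}
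Let $1<p<\infty$ and let $a=(a_i)_{i\le n}$ satisfy $\|a\|_{C_p}<1$. There is an absolutely convergent decomposition $a=\sum_{j\in\Z}a^j$ with
$$\big\|(2^{-j/p}a_i^j)_{i,j}\big\|_C\lesssim1\qquad\text{and}\qquad\big\|(2^{j/p'}a_i^j)_{i,j}\big\|_R\lesssim1.$$
\end{lemma}

\begin{proof}
Let $\theta=1/p$. There is a bounded continuous function $F$ on the strip $0\le\operatorname{Re}z\le1$, analytic in the interior, with $F(\theta)=a$, $\|F(it)\|_C\le1$ and $\|F(1+it)\|_R\le1$. Put $\tau=2\pi/\log2$ and
$$g(z)=e^{z^2}\,\frac{2^z-1}{z\log2},\qquad G(z)=\sum_{k\in\Z}g(z-\theta+ik\tau)\,F(z+ik\tau).$$
We have $g(0)=1$ and $g(ik\tau)=0$ for $k\ne0$, while $\sum_k|g(z+ik\tau)|\lesssim1$ for $|\operatorname{Re}z|\le1$. Hence $G(\theta)=a$, $\|G(it)\|_C\lesssim1$ and $\|G(1+it)\|_R\lesssim1$.

Since $G$ has period $i\tau$, it has a Laurent expansion $G(z)=\sum_j2^{j(z-\theta)}a^j$. Its Fourier coefficients on the two boundary lines are $2^{-j\theta}a^j$ and $2^{j(1-\theta)}a^j$. Parseval's identity for matrix-valued functions gives both estimates.
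\end{proof}

\subsection{Gaussian matrices}

Let $Y_1,Y_2,\dots$ be independent $N\times N$ random matrices whose entries are independent centered complex Gaussians of variance $1/N$. Haagerup and Thorbj\o rnsen \cite{HT} proved that for every finite family $a$ of scalar matrices, almost surely
\begin{equation}\label{HT}
\limsup_{N\to\infty}\Big\|\sum_ia_i\ten Y_i\Big\|\le\|a\|_R+\|a\|_C.
\end{equation}
The same holds for the complex conjugates $\overline{Y_i}$. Moreover, $N^{-1}\tr(Y_iY_j^*)\to\delta_{ij}$ almost surely.

\begin{lemma}\label{gauss}
Let $2\le q<\infty$ and assume that $\sigma_n(X;1,q)\le Kn^{1/2q'}$ for all $n$. Let $F$ be a subspace of a matrix algebra and $u:F\to M_d(X)$ a linear map. Then every finite family $a$ in $F$ satisfies
$$\Big\|\sum_ie_i\ten u(a_i)\Big\|_{M_d(C_q\ten_hX)}\le2K\,\|u\|_{cb}\,\|a\|_R^{1/q}\,\|a\|_C^{1/q'}.$$
\end{lemma}

\begin{proof}
Assume $\|u\|_{cb}=1$ and $a\ne0$. Fix integers $P,Q\ge1$ and form the $PN\times QN$ matrices
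$$G_i=\sum_{\alpha\le P,\ \beta\le Q}e_{\alpha\beta}\ten Y_{i\alpha\beta}.$$
Apply \eqref{HT} to the family $(a_i\ten e_{\alpha\beta})$. It shows that the norm of $\sum_iu(a_i)\ten G_i$ in $M_d(C^{PN}\ten_hX\ten_hR^{QN})$ is at most
$$\sqrt Q\,\|a\|_R+\sqrt P\,\|a\|_C+o(1).$$
By \eqref{ident} and the hypothesis, the flip
$$C^{PN}\ten_hX\ten_hR^{QN}\to C_q^{PN}\ten_hC_q^{QN}\ten_hX$$
has cb-norm at most $K(PN)^{1/2q}(QN)^{1/2q'}$. The vectors $G_i/\sqrt{PQN}$ are asymptotically orthonormal in the homogeneous Hilbertian space $C_q^{PN}\ten_hC_q^{QN}$. Letting $N\to\infty$ and writing $\lambda=\sqrt{Q/P}$, we obtain
$$\Big\|\sum_ie_i\ten u(a_i)\Big\|_{M_d(C_q\ten_hX)}\le K\big(\lambda^{1/q'}\|a\|_R+\lambda^{-1/q}\|a\|_C\big).$$
It remains to let $\lambda$ tend to $\|a\|_C/\|a\|_R$.
\end{proof}

\begin{proposition}\label{talagrand}
Let $2<q<\infty$. If $\sigma_n(X;1,q)\le Kn^{1/2q'}$ for all $n$, then
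$$\sigma_n(X;q',q)\le c(q)\,K\,n^{\frac12-\frac1q}\qquad\text{for all }n.$$
\end{proposition}

\begin{proof}
Take a matrix as in \eqref{haag} with $p=q'$. Lemma \ref{Jdec} gives $a=\sum_ja^j$ with $\|a^j\|_C\lesssim2^{j/q'}$ and $\|a^j\|_R\lesssim2^{-j/q}$. We estimate the norm $A_j$ of the matrix $\sum_ie_i\ten ya_i^j$ over $C_q^n\ten_hX$ in two ways. Lemma \ref{gauss}, with $u$ the left multiplication by $y$, gives
$$A_j\lesssim K\,2^{j(1/q'^2-1/q^2)}=K\,2^{j(1-2/q)}.$$
The hypothesis itself gives $A_j\lesssim Kn^{1/2q'}2^{-j/q}$. We use the first bound when $2^j\le\sqrt n$ and the second otherwise. Both geometric series converge, the first because $q>2$, and both sums are at most $c(q)Kn^{1/2-1/q}$.
\end{proof}

\subsection{Change of density}

We now remove the dependence on the dimension. Given matrices $x$ over $X$ and $\xi$ over $X^*$, their matrix pairing is
$$\pair x\xi=\sum_{i,j,k,l}\xi_{kl}(x_{ij})\,e_{ij}\ten e_{kl}.$$
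Recall that $\|x\|=\sup\|\pair x\xi\|$, the supremum being over matrices $\xi$ of all sizes with $\|\xi\|<1$.

Let $y$ and $\eta$ be matrices of norm at most $1$ over $X$ and $X^*$ respectively. For finite families $a,b$ of scalar matrices with the same index set, define
$$B(a,b)=\sum_i\pair{ya_i}{b_i\eta}=\sum_i(1\ten b_i)\,\pair y\eta\,(a_i\ten1).$$
The last expression shows that
\begin{equation}\label{trivial}
\|B(a,b)\|\le\|a\|_C\,\|b\|_R.
\end{equation}
The constants $\rho_m(X)$ provide a second estimate, valid for families of any length.

\begin{lemma}\label{density}
Let $m\ge1$ and let $\mu_i=2^{\nu_i/4}$ with $\nu_i\in\Z$. Writing $\mu a=(\mu_ia_i)$, we have
$$\|B(a,b)\|\le\rho_m(X)\Big(\|\mu a\|_R+\frac{\|\mu^{-1}a\|_C}{\sqrt m}\Big)\Big(\|\mu^{-1}b\|_C+\frac{\|\mu b\|_R}{\sqrt m}\Big).$$
\end{lemma}

\begin{proof}
Assume first that all $\mu_i=1$. Since $(R^m\ten_hX)^*=C^m\ten_hX^*$, any matrices $x_k$ over $X$ and $\xi_k$ over $X^*$ satisfy
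\begin{equation}\label{rho}
\Big\|\sum_{k\le m}\pair{x_k}{\xi_k}\Big\|\le\rho_m(X)\,\Big\|\sum_{k\le m}x_k\ten e_{1k}\Big\|\,\Big\|\sum_{k\le m}\xi_k\ten e_{k1}\Big\|.
\end{equation}
We apply this to
$$x_k=\sum_iya_i\ten Y_{ik},\qquad\xi_k=\sum_ib_i\eta\ten\overline{Y_{ik}}.$$
Factor out $y$ and $\eta$, and use \eqref{HT} for the families $(a_i\ten e_{1k})$ and $(b_i\ten e_{k1})$. The right hand side of \eqref{rho} is then at most
$$\rho_m(X)\big(\sqrt m\,\|a\|_R+\|a\|_C\big)\big(\sqrt m\,\|b\|_C+\|b\|_R\big)+o(1).$$
Up to a permutation of tensor factors, the matrix on the left is
$$\sum_{i,j,k}\pair{ya_i}{b_j\eta}\ten Y_{ik}\ten\overline{Y_{jk}}.$$
On the last two factors apply the state $U\ten\overline V\mapsto N^{-1}\tr(UV^*)$, which is given by the unit vector $N^{-1/2}\sum_he_h\ten e_h$. The result converges to $mB(a,b)$. This proves the lemma when $\mu=1$, for all $y$ and $\eta$.

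To introduce the weights we use a dyadic variant of the construction in \cite{RV}. For a large integer $L$ let $H=\bigoplus_{s=1}^L\C^{2^s}$, with basis $(e_{s,h})$, and consider the unit vector
$$\psi=L^{-1/2}\sum_{s=1}^L2^{-s/2}\sum_{h\le2^s}e_{s,h}\ten e_{s,h}\in H\ten H.$$
For $|\nu|<L$, let $\mathcal V_\nu$ be the set of operators $2^{-(2s+\nu)/4}e$, where $1\le s,s+\nu\le L$ and $e$ is a matrix unit from the block $s+\nu$ to the block $s$. Counting matrix units gives
$$\sum_{v\in\mathcal V_\nu}vv^*\le2^{\nu/2},\qquad\sum_{v\in\mathcal V_\nu}v^*v\le2^{-\nu/2},\qquad\sum_{v\in\mathcal V_\nu}\big\langle(v\ten v)\psi,\psi\big\rangle=1-\frac{|\nu|}L.$$
For the last identity, note that each admissible $s$ contributes $2^{2s+\nu}$ terms equal to $2^{-(2s+\nu)}/L$.

Consider the families $\tilde a=(a_i\ten v)$ and $\tilde b=(b_i\ten v)$, indexed by the pairs $(i,v)$ with $v\in\mathcal V_{\nu_i}$. Then $\|\tilde a\|_R\le\|\mu a\|_R$ and $\|\tilde a\|_C\le\|\mu^{-1}a\|_C$, and likewise for $\tilde b$. By the first part, applied to $y\ten1_H$, $\eta\ten1_H$, $\tilde a$ and $\tilde b$, the matrix
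$$\sum_i\pair{ya_i}{b_i\eta}\ten\sum_{v\in\mathcal V_{\nu_i}}v\ten v$$
satisfies the required bound. We apply the vector state of $\psi$ and let $L\to\infty$.
\end{proof}

The next estimate is the core of Theorem B.

\begin{theorem}\label{key}
Every operator space $X$ satisfies, for $2\le r<\infty$,
$$\gamma_r(X)\lesssim r+\sum_{l\ge0}2^{-l/r'}\rho_{2^l}(X).$$
In particular, if $\rho_n(X)\le Kn^{1/q'}$ for all $n$ and $r>q$, then
\begin{equation}\label{keyconst}
\gamma_r(X)\lesssim r+K\Big(\frac1q-\frac1r\Big)^{-1}.
\end{equation}
\end{theorem}

\begin{proof}
Take a matrix as in \eqref{haag} with $p=r$. The dual of $C_r^n\ten_hX$ is $C_{r'}^n\ten_hX^*$. A matrix of norm less than $1$ over this dual has the form $\sum_ie_i\ten b_i\eta$, with $\|b\|_{C_{r'}}<1$ and $\|\eta\|<1$. Its pairing with the flipped matrix $\sum_ie_i\ten ya_i$ is $B(a,b)$, so this is the quantity we must bound.

Let $\theta=1/r$. By Lemma \ref{Jdec} we can write $a=\sum_ja^j$ and $b=\sum_jb^j$ in such a way that the four numbers
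\begin{equation}\label{four}
\begin{gathered}
\big\|(2^{-j\theta}a_i^j)\big\|_C,\qquad\big\|(2^{j(1-\theta)}a_i^j)\big\|_R,\\
\big\|(2^{-j(1-\theta)}b_i^j)\big\|_C,\qquad\big\|(2^{j\theta}b_i^j)\big\|_R
\end{gathered}
\end{equation}
are $\lesssim1$. By absolute convergence,
$$B(a,b)=\sum_{l\in\Z}B_l,\qquad B_l=\sum_{j\in\Z}B(a^j,b^{j-l}).$$
For any positive numbers $\kappa_j$ we have $B_l=B(\alpha,\beta)$, where
$$\alpha=(\kappa_ja_i^j)_{i,j},\qquad\beta=(\kappa_j^{-1}b_i^{j-l})_{i,j}.$$
Our estimates for finite families apply to $\alpha$ and $\beta$ by truncation in $j$.

If $l<0$, take $\kappa_j=2^{-j\theta}$. Then \eqref{trivial} and \eqref{four} give $\|B_l\|\lesssim2^{l\theta}$. The sum of these bounds is $\lesssim r$.

If $l\ge0$, we use Lemma \ref{density} with
$$m=2^l,\qquad\mu_j=2^{(2j-l)/4},\qquad\kappa_j=2^{j(1-\theta)}\mu_j^{-1}.$$
These choices give
\begin{align*}
\mu_j\kappa_j&=2^{j(1-\theta)},& \mu_j^{-1}\kappa_j^{-1}&=2^{-l(1-\theta)}\,2^{-(j-l)(1-\theta)},\\
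m^{-1/2}\mu_j^{-1}\kappa_j&=2^{-j\theta},& m^{-1/2}\mu_j\kappa_j^{-1}&=2^{-l(1-\theta)}\,2^{(j-l)\theta}.
\end{align*}
By \eqref{four}, the first bracket in Lemma \ref{density} is $\lesssim1$ and the second is $\lesssim2^{-l(1-\theta)}$. Hence $\|B_l\|\lesssim2^{-l/r'}\rho_{2^l}(X)$. Summing over $l$ proves the first assertion. The second follows because $1/r'-1/q'=1/q-1/r$.
\end{proof}

\section{Type, cotype and applications}\label{S3}

\subsection{Factorization through $OH$}

The following criterion is the operator space form of an argument of Kwapie\'n and Maurey. For $E=X$ it is due to Pisier \cite[Chapter 6]{P2}, and the finite rank version is noted in \cite{L2}. We include the proof.

\begin{lemma}\label{criterion}
Let $E\subset X$ be a closed subspace. Assume that
$$\big\|T\ten id_X:S_2^m(X)\to S_2^m(X)\big\|\le K$$
for all $m$ and all contractions $T$ on $S_2^m$ of rank at most $\dim E$. Then there is a map $v:X\to OH(I)$ whose restriction to $E$ is bijective, with $\|v\|_{cb}\le K$ and $\|(v|_E)^{-1}\|_{cb}\le1$.
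\end{lemma}

\begin{proof}
Here $x$ denotes a finite matrix over $E$, $y$ denotes a finite matrix over $X$, and norms are taken in $S_2(X)$. Define a function on $X^*$ by $h_y(\xi)=\sum_{i,j}|\xi(y_{ij})|^2$. Suppose that $h_x\le h_y$. Then $(\xi(y_{ij}))\mapsto(\xi(x_{ij}))$ extends to a contraction $T$ of rank at most $\dim E$, and $(T\ten id)y=x$. Hence $\|x\|\le K\|y\|$.

On the real span of the functions $h_y$, put
$$\mathsf p(h)=\inf\big\{K^2\|y\|^2-\|x\|^2\,\big|\,h\le h_y-h_x\big\}.$$
We have just seen that $\mathsf p(0)=0$. Using block diagonal matrices, it follows that $\mathsf p$ is finite and sublinear. Let $\varphi\le\mathsf p$ be a linear functional. It is positive, because $\mathsf p(h)\le0$ for $h\le0$. Thus $|z|=\varphi(h_z)^{1/2}$ is a Hilbertian seminorm on $X$. The inequalities $\varphi(h_y)\le\mathsf p(h_y)$ and $\varphi(-h_x)\le\mathsf p(-h_x)$ give
$$\sum_{i,j}|y_{ij}|^2\le K^2\|y\|^2\qquad\text{and}\qquad\|x\|^2\le\sum_{i,j}|x_{ij}|^2.$$
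Let $v$ be the canonical map from $X$ to the associated Hilbert space, followed by the orthogonal projection onto the image of $E$. Since $S_2(OH(I))$ is the Hilbert space tensor product, the claimed bounds follow from \eqref{cbSp}.
\end{proof}

\begin{proposition}\label{lewis}
Let $2\le q\le\infty$. Every contraction $T$ on $S_2^m$ of rank at most $n$ satisfies
$$\big\|T\ten id_X:S_2^m(X)\to S_2^m(X)\big\|\le\gamma_q(X)^2\,n^{\frac12-\frac1q}.$$
\end{proposition}

\begin{proof}
Regard $T$ as an operator on $\C^m\ten\C^m$. By homogeneity and \eqref{ident}, it has cb-norm at most $n^{1/2-1/q}$ from $C_q^{m^2}$ to $R_q^{m^2}$, and also from $R_q^{m^2}$ to $C_q^{m^2}$. Let
$$A_0=C_q^m\ten_hX\ten_hC_q^m,\qquad A_1=R_q^m\ten_hX\ten_hR_q^m.$$
The map $T\ten id_X$ has the two factorizations
\begin{gather*}
A_0\to C_q^{m^2}\ten_hX\xrightarrow{T\ten id}R_q^{m^2}\ten_hX\to A_1,\\
A_1\to X\ten_hR_q^{m^2}\xrightarrow{id\ten T}X\ten_hC_q^{m^2}\to A_0.
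\end{gather*}
Each unlabelled arrow moves one factor $C_q^m$ to the left of $X$ or one factor $R_q^m$ to its right. So both compositions have norm at most $\gamma_q(X)^2n^{1/2-1/q}$. The assertion follows by interpolation, since $[A_0,A_1]_{1/2}=[A_1,A_0]_{1/2}=S_2^m(X)$.
\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem A]
In i), the first inequality is \cite[Lemma 3.1]{JP2} and the second is \eqref{dual}. Propositions \ref{toflip} and \ref{talagrand} give
$$\sigma_n(X;q',q)\le c(q)\,\pi_{q,1}^{cb}(X)\,n^{\frac12-\frac1q}.$$
The third inequality now follows from Proposition \ref{fromflip} and \eqref{dual}.

For ii), Proposition \ref{toflip} with $q=2$ says that $\gamma_2(X)\le c_2^{cb}(X)$. By Lemma \ref{basic} and \eqref{dual}, we also have
$$\gamma_2(X)=\gamma_2(X^*)\le c_2^{cb}(X^*)\le t_2^{cb}(X).$$
When $q=2$ the bound in Proposition \ref{lewis} does not depend on the rank. Lemma \ref{criterion} with $E=X$ then gives $d_{cb}(X,OH(I))\le\gamma_2(X)^2$. Conversely, $OH(I)$ has cb-type $2$ and cb-cotype $2$, because $S_2(OH(I))$ is a Hilbert space.
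\end{proof}

\begin{proof}[Proof of Theorem B]
We first show that each condition implies vii) with the same $q$. For i), Lemma \ref{basic} and Proposition \ref{toflip} give
\begin{equation}\label{rhopi}
\rho_n(X)\le\pi_{q,1}^{cb}(X)\,n^{1/q'}.
\end{equation}
Condition ii) implies i). Condition iii) implies vii) for $X^*$, and $\rho_n(X^*)=\rho_n(X)$. Condition iv) implies iii) by \eqref{dual}.

Assume vi). The map $x\mapsto\sum_kx_{1k}e_{k1}$ is a complete contraction from $S_{q'}$ to $S_q$, because $R_{q'}=C_q$. On the first row, its $X$-valued extension is the flip $X\ten_hC_q\to C_q\ten_hX$. In the same way $x\mapsto\sum_kx_{k1}e_{1k}$ yields the flip $R_q\ten_hX\to X\ten_hR_q$. Thus $\gamma_q(X)<\infty$, and vii) follows from Lemma \ref{basic}.

Assume v) and let $Z=S_2(X)$. Recall from \cite{P2} that the completely $q$-summing norm of $u:S_\infty\to Z$ is
$$\pi_q^o(u)=\big\|id\ten u:S_q\ten_{\min}S_\infty\to S_q(Z)\big\|.$$
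By the closed graph theorem, $\pi_q^o(u)\le K\|u\|_{cb}$ for some $K$ and all $u$. Given $z_1,\dots,z_n\in Z$, the map $u(x)=\sum_{k\le n}x_{k1}z_k$ has cb-norm $\|\sum_kz_k\ten e_k\|_{Z\ten_hR^n}$. The tensor $\sum_{k\le n}e_{k1}\ten e_{k1}\in S_q\ten_{\min}S_\infty$ has norm $\|id:R^n\to C_q^n\|_{cb}=n^{1/2q'}$. Testing $u$ on it and using \eqref{ident}, we get
$$\Big\|\sum_ke_k\ten z_k\Big\|_{R^n\ten_hZ}\le n^{1/2q'}\Big\|\sum_ke_k\ten z_k\Big\|_{C_q^n\ten_hZ}\le Kn^{1/q'}\Big\|\sum_kz_k\ten e_k\Big\|_{Z\ten_hR^n}.$$
The flip $R^n\ten_hOH\to OH\ten_hR^n$ is completely contractive. Using it for the first and the last arrow, we see that
$$S_2(X\ten_hR^n)\to Z\ten_hR^n\to R^n\ten_hZ\to S_2(R^n\ten_hX)$$
has norm at most $Kn^{1/q'}$. By \eqref{cbSp}, this bounds the cb-norm of the flip $X\ten_hR^n\to R^n\ten_hX$. Exchanging rows and columns bounds the other flip, and vii) follows.

Now assume vii). By Theorem \ref{key}, $\gamma_r(X)=\gamma_r(X^*)$ is finite for every $r\in(q,\infty)$. Fix such an $r$. Lemma \ref{basic} gives vii) for $r$. It also allows us to apply Proposition \ref{fromflip} to $X$ and to $X^*$, so that by \eqref{dual}
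\begin{equation}\label{all}
\max\big\{c_r^{cb}(X),\,c_r^{cb}(X^*),\,t_{r'}^{cb}(X)\big\}\le\gamma_r(X)^2.
\end{equation}
This proves i) to iv) for $r$. For vi) we use $R_{r'}=C_r$ and the factorization
$$S_{r'}(X)\to S_{r'}\ten_hX\xrightarrow{T\ten id}S_r\ten_hX\to S_r(X).$$
The first arrow moves $C_r$ to the left of $X$ and the last moves $R_r$ to its right. The cb-norm of the composition is thus at most $\gamma_r(X)^2\|T\|_{cb}$.

Finally, choose $q<s<r$. Then $\gamma_s(Z)\le\gamma_s(X)<\infty$, so $Z$ has cb-cotype $s$ by \eqref{all}. The Junge--Parcet theorem factors every $u:M_n\to Z$ through a two-sided multiplication $M_n\to S_r^n$, $x\mapsto axb$. The $\pi_r^o$ norm of this multiplication is at most $\|a\|_{2r}\|b\|_{2r}$, see \cite[Chapter 5]{P2}. Hence $\pi_r^o(u)\le K\|u\|_{cb}$ with $K$ independent of $n$, and v) follows by density.
\end{proof}

The proof shows that
\begin{equation}\label{index}
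q(X)=\inf\big\{q\ge2\,\big|\,\gamma_q(X)<\infty\big\}=\inf\big\{q\ge2\,\big|\,\rho_n(X)=O(n^{1/q'})\big\}.
\end{equation}

\begin{proof}[Proof of Theorem C]
Let $Z=S_2(X)$ and let $E\subset Z$ have dimension $n$. For $2\le r\le\infty$ we have $\gamma_r(Z)\le\gamma_r(X)$. When this is finite, Proposition \ref{lewis} and Lemma \ref{criterion} produce $v:Z\to OH_n$ with
\begin{equation}\label{upper}
\|v\|_{cb}\,\|(v|_E)^{-1}\|_{cb}\le\gamma_r(X)^2\,n^{\frac12-\frac1r}.
\end{equation}
This bounds both $d_{cb}(E,OH_n)$ and the cb-norm of the projection $(v|_E)^{-1}v$. The choice $r=\infty$ gives $\Delta_n(X)\le\sqrt n$. The choices $r>q(X)$ give the remaining upper estimates.

For the lower estimate we claim that $\sigma_n(X;2,2)\le\Delta_n(X)$. Factors of type $OH$ commute with one another in a Haagerup product. By \eqref{cbSp}, the cb-norm of the flip $X\ten_hOH_n\to OH_n\ten_hX$ is therefore the norm of the flip $Z\ten_hOH_n\to OH_n\ten_hZ$. Each element of $Z\ten_hOH_n$ lies in $E\ten_hOH_n$ for some $n$-dimensional $E\subset Z$. On that subspace the flip has norm at most $d_{cb}(E,OH_n)$, since it is isometric when $E=OH_n$. The reverse flip is treated in the same way, and the claim follows.

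Let $n\ge2$ and write $\Delta_n(X)=n^{1/2-1/q}$ with $2\le q\le\infty$. By the claim and Lemma \ref{basic},
$$\rho_n(X)\le\sqrt n\,\sigma_n(X;2,2)\le n^{1/q'},$$
and so $\rho_m(X)=O(m^{1/q'})$. By \eqref{index} we get $q(X)\le q$, which is the lower estimate.
\end{proof}

\begin{remark}\label{log}
Combining \eqref{rhopi}, \eqref{keyconst} and \eqref{upper} with $\frac1r=\frac1q-\frac1{2q(1+\log n)}$ gives
$$\Delta_n(X)\lesssim q^2\,\pi_{q,1}^{cb}(X)^2\,(1+\log n)^2\,n^{\frac12-\frac1q}.$$
For $q=2$, a completely $(2,1)$-summing identity thus forces a polylogarithmic distance to $OH_n$. We do not know whether it forces $X$ to be completely isomorphic to $OH(I)$.
\end{remark}

\begin{remark}
Theorem B cannot be stated with $r=q$. The space $OH$ has cb-cotype $2$, but it fails v) for $q=2$ by Junge's counterexample to the little Grothendieck inequality \cite{J}.
\end{remark}

\subsection{Applications I. Operator spaces}

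\begin{proof}[Proof of Corollary B1]
The identity $q(X^*)=q(X)$ is part of Theorem B. Since cb-cotype passes to subspaces and $(X/X_0)^*\subset X^*$, we get $q(X/X_0)\le q(X)$. The formula for $X\ten_hY$ follows from \eqref{index} and Lemma \ref{basic} iv), because $X$ and $Y$ embed into $X\ten_hY$.

If $q(X)<\infty$, then $S_p(X)$ has type $p$ for some $p>1$, so it is K-convex by Pisier's theorem \cite{P6}. K-convexity of $S_p(X)$ does not depend on $p\in(1,\infty)$, see \cite{JP1}.
\end{proof}

In particular, a Banach space containing $\ell_1^n$ uniformly carries no operator space structure of finite cb-cotype.

We next show that finite cb-cotype is incompatible with exactness in infinite dimensions. The exactness constant $\ex(E)$ of a finite dimensional operator space is the infimum of $d_{cb}(E,F)$ over all subspaces $F$ of matrix algebras. The following result extends Pisier's estimate $\ex(OH_n)\gtrsim n^{1/4}$ from \cite{P5}.

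\begin{theorem}\label{exact}
Let $2\le q<\infty$. Every $n$-dimensional subspace $E\subset X$ satisfies
$$\ex(E)\ge\frac{n^{1/2q}}{9\,\pi_{q,1}^{cb}(X)}.$$
\end{theorem}

\begin{proof}
For $x\in E^n$ let $\|x\|_R$ and $\|x\|_C$ be its norms as a row and as a column. Choose $x$ which maximizes $|\det x|$, computed in a fixed basis of $E$, subject to $\|x\|_R\|x\|_C=1$. Replacing $X$ by $X^{\op}$ if necessary, we may assume $\|x\|_R\le\|x\|_C$. Proposition \ref{toflip} and Lemma \ref{gauss}, applied to isomorphisms $u:F\to E$, give
\begin{equation}\label{exup}
\|x\|_{C_q^n\ten_hE}\le2\,\pi_{q,1}^{cb}(X)\,\ex(E)\,\|x\|_C.
\end{equation}

The left hand side is the infimum of $\|\alpha\|_{2q}$ over all factorizations $x=\alpha y$, where $\alpha$ is a scalar matrix and $y$ is a column over $E$ of norm at most $1$. Given such a factorization, at most $n/4$ singular values of $\alpha$ exceed $(4/n)^{1/2q}\|\alpha\|_{2q}$. So there is a projection $e\in M_n$ of rank at least $3n/4$ with
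$$\|ex\|_C\le(4/n)^{1/2q}\|\alpha\|_{2q}.$$
Let $z=(1+3e)x$. Then $|\det z|\ge4^{3n/4}|\det x|$, and maximality forces $\|z\|_R\|z\|_C\ge8$. Since $\|z\|_R\le4\|x\|_R$, we get $\|z\|_C\ge2\|x\|_C$, and therefore $\|ex\|_C\ge\frac13\|x\|_C$. It follows that
$$\|x\|_{C_q^n\ten_hE}\ge\tfrac13\,(n/4)^{1/2q}\,\|x\|_C.$$
We compare this with \eqref{exup} and note that $6\cdot4^{1/2q}<9$.
\end{proof}

\begin{remark}
The exponent $1/2q$ is optimal. The space $R_q\cap C_q$ is completely isomorphic to a subspace of $S_q$, so it has cb-cotype $q$. By \eqref{ident}, its subspace $R_q^n\cap C_q^n$ is within cb-distance $n^{1/2q}$ of $R^n\cap C^n$, which is a space of matrices.
\end{remark}

\subsection{Applications II. Noncommutative $L_p$ spaces}

We use two results of \cite{JP2}. By Lemma 3.2 there, $L_r(\mathcal N)$ has cb-cotype $\max(r,r')$. By Theorem A and the proof of Corollary A1 there, a subspace $X\subset L_p(\mathcal M)$ embeds completely isomorphically into $L_r(\mathcal M)$ whenever $p<r<s'<2$ and $id_{X^*}$ is completely $(s,1)$-summing.

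\begin{proof}[Proof of Corollary B2]
If $X$ embeds into $L_r(\mathcal N)$ with $r\le2$, then $q(X)\le r'$, that is, $r\le q(X)'$. In particular $p\le q(X)'$. Conversely, let $p<r<q(X)'$ and choose $q(X)<s<r'$. Since $q(X^*)=q(X)$, the identity of $X^*$ is completely $(s,1)$-summing. Hence $X$ embeds into $L_r(\mathcal M)$, and the supremum equals $q(X)'$.

By \eqref{index}, we have $q(X)'>p$ if and only if $\rho_m(X)=O(m^\beta)$ for some $\beta\in[\frac12,\frac1p)$. By Lemma \ref{basic} iii), this is equivalent to $\rho_n(X)<n^{1/p}$ for some $n$.
\end{proof}

\begin{remark}
A space $X=[X_0,OH]_\theta$ satisfies $\gamma_{2/\theta}(X)\le1$, by interpolation between $\gamma_\infty(X_0)\le1$ and $\gamma_2(OH)=1$. Thus every subspace of a quotient of $X$ has critical exponent at most $2/\theta$. We do not know whether all spaces of finite cb-cotype arise from interpolation with $OH$ in the sense of \cite{P4}, or even whether they are all reflexive. For subspaces of noncommutative $L_1$ spaces, Corollary B2 shows that finite cb-cotype is equivalent to complete embeddability into some $L_r$ with $1<r\le2$.
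\end{remark}

\end{document}
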